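\documentclass{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\thalf}{\tfrac12}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ex}{\mathbb E_\chi}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Non-vanishing beyond one half in Galois orbits]{Non-vanishing of more than half of the Dirichlet $L$-functions in a Galois orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Khan, Mili\'cevi\'c and Ngo showed that $L(\frac12,\chi)\ne0$ for asymptotically at least one third of the characters in any Galois orbit of primitive characters modulo a large power of a fixed odd prime. We raise this proportion to an absolute constant greater than one half. The result is uniform in the prime, holds for every modulus $q$ whose radical is at most a small power of $q$, and extends to thin orbits of size $q^{1-\delta}$. The proof uses a $p$-adic uncertainty principle for bilinear forms in Kloosterman sums, together with a barrier argument which removes the part of the mollified $L$-function whose mean square we cannot evaluate.
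\end{abstract}

\maketitle

\section{Introduction}

It is expected that $L(\frac12,\chi)\neq0$ for every primitive Dirichlet character $\chi$. The mollifier method proves this for a positive proportion of the primitive characters to a large modulus $q$. Iwaniec and Sarnak \cite{IS} obtained the proportion $\frac13-\epsilon$. The constant was raised to $0.3411$ by Bui \cite{Bui}, to $\frac7{19}$ by Qin and Wu \cite{QW}, and to $\frac38$ by Durkan and Pearce-Crump \cite{DP}, who also reach $\frac25$ for certain special moduli. For prime $q$, the constants $\frac38$ and $\frac5{13}$ were obtained in \cite{KN} and \cite{KMN2}. Under the Generalized Riemann Hypothesis, the one-level density of zeros gives $\frac12$ (see \cite{HR}). This value has been passed with the help of an additional average over the modulus, unconditionally by Pratt \cite{Pratt} and conditionally by Drappeau, Pratt and Radziwi\l\l\ \cite{DPR}.

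The primitive characters modulo $q$ fall into Galois orbits $\cO=\{\chi^a:(a,\phi(q))=1\}$. Khan, Mili\'cevi\'c and Ngo \cite{KMN} conjectured that there is a constant $c>0$ such that
\begin{equation}\label{conj}
\frac1{|\cO|}\,\#\{\chi\in\cO: L(\thalf,\chi)\ne0\}\ge c-\epsilon
\end{equation}
whenever $|\cO|>q^\epsilon$ and $q$ is large. They proved this with $c=\frac13$ for $q=p^k$, where $p$ is an odd prime and $k$ is large in terms of $p$ and $\epsilon$. We know of no published improvement of this constant. Even for the union of all orbits modulo $p^k$, the best published constant appears to be the $\frac38$ of \cite{DP}. Throughout, $q_0=\prod_{p\mid q}p$ denotes the radical of $q$.

\begin{theorem}\label{mainthm}
There is an absolute constant $\delta>0$ with the following property. If $q>1$ and $q_0\le q^\delta$, then every Galois orbit $\cO$ of primitive characters modulo $q$ satisfies
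\begin{equation}\label{main}
\#\{\chi\in\cO: L(\thalf,\chi)\ne0\}\ge(\thalf+\delta)|\cO|.
\end{equation}
In particular, this holds for $q=p^k$, for every prime $p$ and every $k\ge1/\delta$.
\end{theorem}

Since the proportion exceeds one half, it follows that for any $a$ coprime to $\phi(q)$, however large, at least $2\delta|\cO|$ characters $\chi\in\cO$ have $L(\frac12,\chi)L(\frac12,\chi^a)\ne0$. The constant $\delta$ is extremely small and we have not computed it. The expected proportion is $1$, and our method does not approach that value.

\bigskip

Let $Y=L(\frac12,\chi)M(\chi)$, where $M$ is a mollifier of length $q^\theta$. The two-piece mollifier of Michel and VanderKam \cite{MV} amounts to working with $\re Y$. It gives the proportion $\frac{2\theta}{1+2\theta}$ if the means of both $|Y|^2$ and $Y^2$ can be evaluated. The first mean is known for $\theta<\frac12$, by \cite{IS} for the full family and by \cite{KMN} for orbits. The second involves the root number, and it is the obstacle in \cite{KN,KMN2,QW,DP}. We evaluate it for all $\theta<\frac12$ by means of the following estimate, in which $\Kl(n;q)=q^{-1/2}S(n,1;q)$ is the normalized Kloosterman sum and $e_q(x)=e^{2\pi ix/q}$.

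\begin{theorem}\label{bilinear}
For $0<\eta<1$ there are $\delta(\eta),A(\eta)>0$ such that the following holds. Let $(c,q)=1$, and let $K(m,n)$ be one of
\[
\Kl(cmn;q),\qquad \Kl(cm\bar n;q),\qquad e_q(c\,\bar m\bar n),
\]
where an inverted variable is restricted to be coprime to $q$. Then for all complex $a_m,b_n$,
\[
\sum_{|m|,|n|\le q^{1-\eta}}a_mb_nK(m,n)\ll_\eta q_0^{A(\eta)}q^{\frac12-\delta(\eta)}\|a\|_2\|b\|_2 .
\]
\end{theorem}

Plancherel's theorem gives the bound $q^{1/2}\|a\|_2\|b\|_2$, so the point is to save a power of $q$ when both variables are nearly complete. For bounds aimed at variables of size about $q^{1/2}$, see \cite{MQW,Pas,BP}. Like Pascadi \cite{Pas}, we bound an operator norm by a trace. Our trace becomes a Weyl sum in many variables, whose non-degeneracy comes from iterated commutators of vector fields. This way of using high powers of $T^*T$ is modelled on the theory of Radon transforms \cite{CNSW,IMMS}.

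To pass one half we take $\theta=\frac12+u$ with $u$ small, although we cannot evaluate either mean for such a mollifier. Consider the terms of $Y$ in which the variable of the $L$-function is $q^\alpha$ and that of the mollifier is $q^\beta$. The functional equation replaces $\alpha$ by $1-\alpha$. These terms can therefore be written as a sum of length less than $q$ if
\begin{equation}\label{region}
\beta<\max(\alpha,1-\alpha),
\end{equation}
and we compute mean squares throughout this region. What is left is a small triangle at $(\frac12,\frac12)$, and we show that its contribution is negligible in $L^1$. The reason is the better than square-root cancellation discovered by Harper \cite{Har1,Har2}, of which we prove a qualitative variant. Finally, the unknown part of the mean of $Y^2$ is bounded by the corresponding mean square. This alone would cancel exactly the gain from the longer mollifier. But Theorem \ref{bilinear} shows that the terms with small $\alpha$ may be left out of this bound, and a net gain remains.

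\bigskip

We do not need the $p$-adic Roth theorem used in \cite{KMN}. All we use about an orbit is that it is a union of cosets of a large group, and Theorem \ref{mainthm} is a special case of the next result.

\begin{theorem}\label{cosetthm}
There is an absolute constant $\delta>0$ with the following property. Let $q>1$ and $q_0\le q^\delta$. Let $\cO$ be a set of primitive characters modulo $q$ which is a union of cosets of a subgroup of index at most $q^\delta$ in the group of all characters modulo $q$. Then \eqref{main} holds.
\end{theorem}

In Section \ref{thin} we deduce Theorem \ref{mainthm}, and also \eqref{main} for the thin Galois orbits of \cite{KMN} down to a size $q^{1-\delta'}$ with $\delta'>0$ absolute.

\section{Preliminaries}

\subsection*{Notation}
We put $\cL=\log q$, and $p,\ell$ denote primes. The number $\epsilon>0$ is arbitrarily small and may change from line to line. Every integral over a vertical line includes the factor $1/2\pi i$.

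Except in Section \ref{UP} and in the proof of Theorem \ref{bilinear}, we work along a fixed sequence of pairs $(q,\cO)$ with $q\to\infty$ and $q_0=q^{o(1)}$. Here $\cO$ is a non-empty set of primitive characters modulo $q$, all of parity $\chi(-1)=(-1)^\iota$, and is a union of cosets of a subgroup $\mathcal H$ of index $q^{o(1)}$. We write $\Ex$ for the average over $\chi\in\cO$. Limits are taken along the sequence unless otherwise stated. We will prove that
\begin{equation}\label{goal}
\limsup\ \Ex 1_{L(1/2,\chi)=0}<\thalf .
\end{equation}
This implies Theorem \ref{cosetthm}. Indeed, if that theorem failed for $\delta=1,\frac12,\frac13,\dots$, then the worse parity class of each counterexample would give a sequence violating \eqref{goal}, since passing to a parity class at most doubles the index.

A \emph{test function} is a smooth compactly supported function whose derivatives of order $n$ are bounded by $C^{n+1}n!^{4/3}$ for some $C$. This Gevrey class is closed under products and affine changes of variable, and it contains cutoff functions, approximate identities and partitions of unity \cite[\S\S1.3--1.4]{Hor}. For a test function $F$ on $\R^2$ we put
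\[
\widetilde F(a,b)=\iint F(\alpha,\beta)e^{a\alpha+b\beta}\,d\alpha\,d\beta,\qquad \partial F=\frac{\partial F}{\partial\alpha}-\frac{\partial F}{\partial\beta},\qquad \supp^+F=\supp F\cap[0,\infty)^2 .
\]
In fixed vertical strips, $\widetilde F(a,b)\ll\exp(-c(|a|+|b|)^{3/4})$ for some $c>0$. We use the same transform in one variable. Our basic object is
\[
D_F=D_F(\chi)=\sum_{n,m\ge1}\frac{\mu(m)\chi(nm)}{\sqrt{nm}}F\Big(\frac{\log n}{\cL},\frac{\log m}{\cL}\Big).
\]
By M\"obius inversion,
\begin{equation}\label{one}
D_F=g(0)\quad\text{if }F(\alpha,\beta)=g(\alpha+\beta)\text{ for all }\alpha,\beta\ge0 .
\end{equation}

\subsection{Approximate functional equations}
Let $\varepsilon_\chi=i^{-\iota}\tau(\chi)q^{-1/2}$ be the root number. The functional equation \cite[Theorem 4.15]{IK} reads
\[
L(\thalf+s,\chi)=\varepsilon_\chi q^{-s}\gamma(s)L(\thalf-s,\bar\chi),\qquad \gamma(s)=\pi^s\frac{\Gamma(\frac14+\frac{\iota-s}2)}{\Gamma(\frac14+\frac{\iota+s}2)}.
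\]

\begin{lemma}\label{afe}
For a test function $F$ and $\chi\in\cO$, we have
\[
D_F(\chi)=\varepsilon_\chi\sum_{h,m\ge1}\frac{\mu(m)\chi(m)\bar\chi(h)}{\sqrt{hm}}F^*(h,m),
\]
where
\begin{equation}\label{Fstar}
F^*(h,m)=\int_{(1)}\int_{(-1)}\widetilde F(a,b)\gamma(a/\cL)e^{-a}h^{a/\cL}m^{-b/\cL}\,da\,db\ll1 .
\end{equation}
Suppose that $F$ is supported in $[\alpha_0,\infty)\times[\beta_0,\beta_1]$. Then $F^*(h,m)$ vanishes unless $q^{\beta_0}\le m\le q^{\beta_1}$, and $F^*(h,m)\ll_A(q^{1-\alpha_0}/h)^A$ for every $A\ge1$.
\end{lemma}

\begin{proof}
Fix $m$ and let $V=F(\cdot,\log m/\cL)$. The sum over $n$ equals $\int_{(\cL)}\widetilde V(a)L(\frac12+a/\cL,\chi)\,da$. Move the line to $\re a=-A\cL$, apply the functional equation and expand the Dirichlet series. On this line $\gamma(a/\cL)\ll|a|^A$, and integration by parts gives $\widetilde V(a)\ll_j q^{-A\alpha_0}|a|^{-j}$. This proves the last bound. Since $\gamma$ is holomorphic for $\re s<\frac12$, each integral may then be moved to $\re a=-1$.
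\end{proof}

Thus $h$ may always be restricted to $h\le q^{1-\alpha_0+\epsilon}$. After this is done, \eqref{Fstar} separates the variables $h$ and $m$ at bounded cost.

\subsection{Character averages}
Let $\cC\subseteq(\Z/q\Z)^\times$ be the subgroup annihilated by $\mathcal H$. Then $|\cC|=q^{o(1)}$, and $\Ex\chi(n)=0$ unless $n\in\cC$.

\begin{lemma}\label{rootavg}
Put $w_c=\Ex\chi(c)$. For $(n,q)=1$ we have
\[
\Ex\varepsilon_\chi\chi(n)=\frac{i^{-\iota}}{\sqrt q}\sum_{c\in\cC}w_c\,e_q(c\bar n),\qquad \Ex\varepsilon_\chi^2\chi(n)=\frac{(-1)^{\iota}}{\sqrt q}\sum_{c\in\cC}w_c\Kl(c\bar n;q).
\]
\end{lemma}

\begin{proof}
By Fourier inversion, $|\cO|^{-1}1_{\cO}(\chi)=\phi(q)^{-1}\sum_{c\in\cC}w_c\bar\chi(c)$. Open the Gauss sums and sum over all $\chi$ modulo $q$.
\end{proof}

For a positive rational $\rho=r/s$ in lowest terms, put $\Ht\rho=rs$, and write $\rho\in\cC$ if $(rs,q)=1$ and $r\bar s\in\cC$. The next two lemmas deal with large and with small heights. Their counting arguments, by spacing and by products of coloured fractions, appear in Pa\c sol and \c Turca\c s \cite[Lemma 9]{PT}.

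\begin{lemma}\label{large}
Fix $\eta,\eta'>0$. Suppose that $c(x,y)\ll_\epsilon q^\epsilon$ is supported on $xy\le q^{2-\eta}$, and put
\[
\cD(\chi)=\sum_{x,y}\frac{c(x,y)\chi(x)\bar\chi(y)}{\sqrt{xy}},\qquad \widehat\cD(\rho)=\sum_{\substack{x/y=\rho\\(xy,q)=1}}\frac{c(x,y)}{\sqrt{xy}} .
\]
Then
\[
|\Ex\cD(\chi)-\widehat\cD(1)|\le\sum_{\rho\in\cC,\ 1<\Ht\rho\le q^{\eta'}}|\widehat\cD(\rho)|+o(1).
\]
\end{lemma}

\begin{proof}
We have $\Ex\cD=\sum_{\rho\in\cC}w_\rho\widehat\cD(\rho)$ and $\widehat\cD(\rho)\ll q^\epsilon(\Ht\rho)^{-1/2}$. Distinct reduced fractions $r/s$ with $r\asymp X$, $s\asymp Y$ in one class modulo $q$ differ by $\gg q/Y^2$, so there are $O(1+XY/q)$ of them. Hence the terms with $\Ht\rho>q^{\eta'}$ contribute $\ll|\cC|q^\epsilon(q^{-\eta'/2}+q^{-\eta/2})$.
\end{proof}

\begin{lemma}\label{small}
For $T\ge1$, the sum
\[
\sum_{\rho\in\cC,\ 1<\Ht\rho\le q^{1/5}}(\Ht\rho)^{-9/20}\prod_{\ell\mid\Ht\rho}\frac{T\log\ell}{\cL}
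\]
is at most $\exp(O(T^{5/7}))$, uniformly for large $q$. For fixed $T$ it tends to $0$.
\end{lemma}

\begin{proof}
Let $2\le Y\le q^{1/4}$, and let $N$ be the number of $\rho\in\cC$ whose height is at most $Y$ and has exactly $\nu\ge1$ distinct prime factors. Colour the primes red or blue at random. For some colouring, at least $2^{-\nu}N$ of these fractions have only red primes in the numerator and only blue primes in the denominator. Multiply $j=\lfloor\cL/(2\log Y)\rfloor$ such fractions. No cancellation occurs, and the product lies in $\cC$ and has height at most $q^{1/2}$. It therefore takes at most $|\cC|$ values. Given the product, there are at most $\binom{j\nu}{\nu}\le(ej)^\nu$ choices for the set of primes in any one factor. By Rankin's trick there are then $O(Y^{1/200})$ choices for that factor. Since $|\cC|^{1/j}\le Y^{1/200}$ for large $q$, we obtain
\[
N\ll(e\cL/\log Y)^\nu\,Y^{1/100}.
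\]
For each such $\rho$, the inequality of the means gives $\prod_{\ell\mid\Ht\rho}\log\ell\le(\nu^{-1}\log Y)^\nu$. Also $Y\ge\nu!\ge(\nu/e)^\nu$ if $N\neq0$. The terms with $Y/2<\Ht\rho\le Y$ therefore contribute
\[
\ll Y^{-1/25}\sum_{\nu\ge1}\big(e^2T\nu^{-7/5}\big)^\nu\le Y^{-1/25}\exp(O(T^{5/7})).
\]
Summing over dyadic $Y$ proves the first claim. It also proves the second, because each individual term of the sum tends to $0$.
\end{proof}

\subsection{Mollifiers}\label{mollifiers}
Put $\delta_1=\min(\delta(\frac13),\frac1{10})$, with $\delta(\cdot)$ as in Theorem \ref{bilinear}. We will prove the following three propositions.

\begin{proposition}\label{hermitian}
Let $F,G$ be test functions such that \eqref{region} holds on $\supp^+F$ and on $\supp^+G$. Then
\[
\lim\Ex D_F\overline{D_G}=F(0,0)\overline{G(0,0)}+\int_0^\infty\!\!\int_0^1\partial F\,\overline{\partial G}\,d\alpha\,d\beta .
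\]
\end{proposition}

\begin{proposition}\label{cross}
Let $F,G$ be test functions. Suppose that every pair $(\alpha,\beta)\in\supp^+F$, $(\alpha',\beta')\in\supp^+G$ satisfies at least one of the following conditions:
\begin{enumerate}
\item[(i)] $\alpha+\beta+\alpha'+\beta'<2$;
\item[(ii)] $\beta+\beta'<1$;
\item[(iii)] $\alpha+\beta<\frac23$, $\beta'<\frac23$ and $\alpha'>1-\delta_1$.
\end{enumerate}
Then $\lim\Ex D_FD_G=F(0,0)G(0,0)$.
\end{proposition}

\begin{proposition}\label{centre}
Let $V,W$ be test functions on $\R$, and put
\begin{equation}\label{Cu}
C_u(\alpha,\beta)=V\Big(\frac{\alpha-1/2}u\Big)W\Big(\frac{\beta-1/2}u\Big).
\end{equation}
Then $\limsup\Ex|D_{C_u}|$ tends to $0$ as $u\to0^+$.
\end{proposition}

We now deduce \eqref{goal}. All test functions in this deduction are real. Put $b=\delta_1/4$. Fix a test function $U$ supported in $(-\infty,1)$ with
\[
U(-1)=2,\qquad\int_\R U'^2\le2+\frac b2 .
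\]
To obtain one, smooth the piecewise linear function through $(-K,0)$, $(-1,2)$, $(1,0)$ with $K$ large. For small $u>0$, let $P_1(\beta)=uU((\beta-\frac12)/u)$. The linear function on $[0,\frac12-u]$ with end values $1$ and $2u=P_1(\frac12-u)$ has Dirichlet integral $2-4u$. By approximation, there is a test function $P_0$ supported in $\beta<\frac12-u$ such that $P=P_0+P_1$ satisfies $P(0)=P_0(0)=1$ and
\begin{equation}\label{energy}
\int_0^\infty P'^2\le(2-4u+u^2)+\Big(2+\frac b2\Big)u .
\end{equation}

Let $V_0$ be a test function equal to $1$ on $[0,10]$. By partial summation,
\begin{equation}\label{LM}
D_{V_0(\alpha)P(\beta)}=L(\thalf,\chi)\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}P\Big(\frac{\log m}\cL\Big)+O(q^{-1}).
\end{equation}
In \eqref{Cu}, take $V=1$ on $[-2,2]$, and take $W$ supported in $(-1,1)$ and equal to $U$ on $[-\frac12,\infty)$. Put
\[
F_0=V_0(\alpha)P_0(\beta),\qquad F_1=V_0(\alpha)P_1(\beta)-uC_u,\qquad Y=D_{F_0+F_1}.
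\]
Then $F_1$ vanishes when $|\alpha-\frac12|\le2u$ and $\beta\ge\frac12-\frac u2$, and it is supported in $\beta<\frac12+u$. So \eqref{region} holds on $\supp^+F_0$ and $\supp^+F_1$. If $L(\frac12,\chi)=0$, then $Y=-uD_{C_u}+o(1)$ by \eqref{LM}. Since $(1-\frac12\re Y)^2\ge1-|Y|$, it follows that
\begin{equation}\label{ratio}
\begin{aligned}
\Ex1_{L(1/2,\chi)=0}&\le\Ex(1-\thalf\re Y)^2+u\,\Ex|D_{C_u}|+o(1)\\
&=1-\re\Ex Y+\tfrac18\big(\Ex|Y|^2+\re\Ex Y^2\big)+u\,\Ex|D_{C_u}|+o(1).
\end{aligned}
\end{equation}

By \eqref{one}, with $g$ supported near $0$, and Proposition \ref{cross}(ii), we have $\Ex Y\to1$. The first derivatives of $uC_u$ and $P_1$ are $O(1)$. The support of $C_u$ has area $O(u^2)$, and $P_0$ vanishes on it. So Proposition \ref{hermitian} and \eqref{energy} give
\begin{equation}\label{m1}
\lim\Ex|Y|^2=1+\int_0^\infty P'^2+O(u^2)\le3-\Big(2-\frac b2\Big)u+O(u^2).
\end{equation}

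By Proposition \ref{cross}(ii), $\Ex Y^2=1+\Ex D_{F_1}^2+o(1)$. Fix a test function $0\le V_1\le1$ which equals $1$ on $[0,b]$ and is supported in $\alpha<2b$. Put $F_2=V_1(\alpha)P_1(\beta)$ and $F_3=F_1-F_2$. Then
\[
D_{F_1}^2-D_{F_3}^2=D_{F_2}D_{F_1+F_3}.
\]
Proposition \ref{cross} shows that the right side has mean $o(1)$. Indeed, if (i) fails for a pair of points, then $\alpha'>1-2b-2u>1-\delta_1$, so (iii) holds. Now Proposition \ref{hermitian} gives
\begin{equation}\label{m2}
\begin{aligned}
\limsup\re\Ex Y^2&\le1+\lim\Ex|D_{F_3}|^2=1+u\int_0^1(1-V_1)^2\int_\R U'^2+O(u^2)\\
&\le1+\Big(2-\frac{3b}2\Big)u+O(u^2).
\end{aligned}
\end{equation}
Inserting \eqref{m1} and \eqref{m2} into \eqref{ratio}, we find that
\[
\limsup\Ex1_{L(1/2,\chi)=0}\le\frac12-\frac{bu}8+O(u^2)+u\limsup\Ex|D_{C_u}| .
\]
By Proposition \ref{centre}, the right side is less than $\frac12$ for small $u$. This proves \eqref{goal}.

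\subsection{An uncertainty principle}\label{UP}
Write $\Z_q=\prod_{p\mid q}\Z_p$, and extend $e_q$ to $\Z_q$ by reduction modulo $q$. We use the counting measure on $\Z/q\Z$ and the Fourier transform $\hat g(v)=q^{-1/2}\sum_yg(y)e_q(-yv)$. The distance from $x$ to the nearest integer is $\|x\|$.

\begin{proposition}\label{fup}
For $0<\eta<1$ there are $\delta>0$ and $k_1$ with the following property. Let $q>1$ be divisible by $q_0^{k_1}$. Let $H_1(x)=c_1x^{i}$ and $H_2(\xi)=c_2\xi^{j}$, where $c_1,c_2\in\Z_q^\times$ and $(i,j)$ is $(2,2)$, $(2,-2)$ or $(-1,-1)$. Suppose that $f$ is supported on units $y$ with $\|H_1(y)/q\|\le q^{-\eta}$, and that $\hat g$ is supported on units $v$ with $\|H_2(v)/q\|\le q^{-\eta}$. Then
\[
|\langle f,g\rangle|\le4q^{-\delta}\|f\|_2\|g\|_2 .
\]
\end{proposition}

\begin{proof}
Put $d=\lceil3/\eta\rceil$, $B=2^{d+2}d(2d+1)$ and $r=(2d-1)B$. We take $k_1$ large in terms of $d$. Write $q=\prod p^{k_p}$, and define $Q=\prod p^{\lfloor k_p/(d+1/2)\rfloor}$ and $R=q/Q^d$. Then
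\[
q_0\mid Q,\qquad R\mid Q,\qquad R\ge q^{1/(2d+1)},\qquad dQR\le q^\eta/100 .
\]

\emph{Averaging operators.} For an integer $\omega$, let $A_\omega$ multiply a function by $e_q(\omega H_1(y))$, and let $B_\omega$ multiply its Fourier transform by $e_q(\omega H_2(v))$. Both multipliers are taken to be $0$ off the units. Let $\mathcal A$ and $\mathcal B$ be the averages of these operators over
\begin{equation}\label{omega}
\omega=Q(h_1+\dots+h_d),\qquad0\le h_1,\dots,h_d<R .
\end{equation}
The multipliers of $\mathcal A$ and $\mathcal B$ have real part at least $\frac12$ on the supports of $f$ and $\hat g$ respectively. Hence $f=\mathcal A^*f'$ and $g=\mathcal Bg'$, with $\|f'\|_2\le2\|f\|_2$ and $\|g'\|_2\le2\|g\|_2$. The proposition will follow, with $\delta=1/(2r)$, from
\begin{equation}\label{trace}
\|\mathcal{AB}\|^{2r}\le\operatorname{tr}(\mathcal B^*\mathcal A^*\mathcal A\mathcal B)^r\le q^{-1}.
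\end{equation}

\emph{Wave packets.} Let $Q_1=\prod p^{\lceil k_p/2\rceil}$ and $Q_2=q/Q_1$. For $z=(x,\xi,t)\in\Z_q^3$, define
\[
\psi_z(y)=Q_2^{-1/2}1_{y\equiv x\,(Q_1)}e_q(t+\xi(y-x)),\quad\text{so that}\quad\hat\psi_z(v)=Q_1^{-1/2}1_{v\equiv\xi\,(Q_2)}e_q(t-xv).
\]
For $z_0=(x_0,\xi_0,0)$ we have
\begin{equation}\label{inner}
\langle\psi_z,\psi_{z_0}\rangle=1_{x\equiv x_0\,(Q_1)}1_{\xi\equiv\xi_0\,(Q_2)}\,e_q(t-\xi_0(x-x_0)).
\end{equation}
In particular the $\psi_{z_0}$ form an orthonormal basis as $x_0$ and $\xi_0$ run through representatives modulo $Q_1$ and $Q_2$.

Let $q_0\mid\omega$. Then $q$ divides $\omega Q_1^2$ and $\omega Q_2^2$, so first order Taylor expansions of the phases are exact on the supports of $\psi_z$ and $\hat\psi_z$. Thus, if $x$, respectively $\xi$, is a unit,
\begin{align*}
A_\omega\psi_z&=\psi_{(x,\ \xi+\omega H_1'(x),\ t+\omega H_1(x))},\\
B_\omega\psi_z&=\psi_{(x-\omega H_2'(\xi),\ \xi,\ t+\omega H_2(\xi)-\omega\xi H_2'(\xi))}.
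\end{align*}
These maps fix $x$ and $\xi$ modulo $q_0$, so only those $z_0$ with $x_0,\xi_0$ both units contribute to the trace. The maps are the time $\omega$ flows of the vector fields $X_{H_1}$ and $X_{H_2}$, where for a Laurent polynomial $H(x,\xi)$ we put
\[
X_H=H_x\partial_\xi-H_\xi\partial_x+(H-\xi H_\xi)\partial_t .
\]
Direct calculation gives
\begin{equation}\label{poisson}
[X_H,X_J]=X_{\{H,J\}},\qquad \big(X_H(t-\xi_0x)\big)(z_0)=H(x_0,\xi_0),
\end{equation}
where $\{H,J\}=H_xJ_\xi-H_\xi J_x$.

Expand the trace in \eqref{trace} in our basis, and detect the two congruences in \eqref{inner} by additive characters. Each diagonal entry becomes an average of quantities $\E\,e_q(\Phi(\boldsymbol\omega))$, where
\[
\Phi(\boldsymbol\omega)=\big(e^{\omega_1X_1}\cdots e^{\omega_{4r}X_{4r}}\lambda\big)(z_0).
\]
Here $X_1,\dots,X_{4r}$ is the pattern $X_{H_2},X_{H_1},X_{H_1},X_{H_2}$ repeated $r$ times. The $\omega_l$ are independent and, up to fixed signs, distributed as in \eqref{omega}. The function $\lambda$ is affine in $(x,\xi,t)$, and its linear part is congruent to $t-\xi_0x$ modulo $Q_2$, hence modulo $R$. It suffices to show that
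\begin{equation}\label{weyl}
|\E\,e_q(\Phi(\boldsymbol\omega))|\le q^{-2}.
\end{equation}

\emph{Differencing.} The formulae for the flows show that $\Phi$ is a power series with coefficients in $\Z_q$. We have $\boldsymbol\omega=Q(\mathbf h_1+\dots+\mathbf h_d)$, where the vectors $\mathbf h_k$ are independent and uniformly distributed modulo $R$. Since $q\mid Q^{d+1}$, the terms of $\Phi$ of degree greater than $d$ may be dropped. Applying the Cauchy--Schwarz inequality once for each $\mathbf h_k$, we get
\begin{equation}\label{bias}
|\E\,e_q(\Phi(\boldsymbol\omega))|^{2^d}\le\E\,e_R\big(\mathcal M(\mathbf y_1,\dots,\mathbf y_d)\big).
\end{equation}
The $\mathbf y_k$ are independent and uniform in $(\Z/R\Z)^{4r}$, and $\mathcal M$ is the symmetric multilinear form with coefficients
\begin{equation}\label{coeff}
\partial_{l_1}\cdots\partial_{l_d}\Phi(0)=(X_{l_1}\cdots X_{l_d}\lambda)(z_0)\qquad(l_1\le\dots\le l_d).
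\end{equation}
The average over any one $\mathbf y_k$ in \eqref{bias} is the indicator that a linear form vanishes. So the right side does not decrease if we restrict the $\mathbf y_k$, one after another, to subgroups (compare \cite{Lov}). We will choose subgroups on which $\mathcal M$ is diagonal.

\emph{Commutators.} There are $J_1,\dots,J_d\in\{H_1,H_2\}$ such that
\[
\varkappa=\{J_d,\{\dots,\{J_2,J_1\}\dots\}\}(x_0,\xi_0)
\]
is a unit times a non-zero integer bounded in terms of $d$. If $j<0$, take $J_1=H_2$ and all other $J_k=H_1$, so that the bracket is $H_1'(x)^{d-1}H_2^{(d-1)}(\xi)$. If $(i,j)=(2,2)$, use $\{\xi^2,x^2\}=-4x\xi$ and $\{x^2,x\xi\}=2x^2$ alternately.

Divide $1,\dots,4r$ into $B$ consecutive blocks of length $4(2d-1)$. In block number $b$, choose indices
\[
l_d<\dots<l_2<l_1<l_2'<\dots<l_d'
\]
such that the field at $l_k$ and at $l_k'$ is $X_{J_k}$. With $\mathbf e_l$ the standard basis vectors, put $\mathbf v_{1,b}=\mathbf e_{l_1}$, and $\mathbf v_{k,b}=\mathbf e_{l_k}-\mathbf e_{l_k'}$ for $k\ge2$. By \eqref{coeff} and \eqref{poisson},
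\[
\mathcal M(\mathbf v_{1,b},\dots,\mathbf v_{d,b})=\big([X_{J_d},[\dots,[X_{J_2},X_{J_1}]\dots]]\lambda\big)(z_0)\equiv\varkappa\pmod R.
\]
On the other hand, $\mathcal M(\mathbf v_{1,b_1},\dots,\mathbf v_{d,b_d})=0$ unless all the $b_k$ are equal. To see this, let $k$ be least with $b_k\ne b_1$. No index occurring in the other $d-1$ vectors lies between the two indices of $\mathbf v_{k,b_k}$. These two indices therefore give the same product in \eqref{coeff}, with opposite signs.

Restrict $\mathbf y_k$ to the span of $\mathbf v_{k,1},\dots,\mathbf v_{k,B}$. Then \eqref{bias} is at most the $B$-th power of the probability that $\varkappa y_2\cdots y_d\equiv0\pmod R$, for independent uniform residues $y_k$. If $p^m\parallel R$, this congruence forces $v_p(y_k)\ge(m-v_p(\varkappa))/d$ for some $k$. For large $k_1$, that event has probability at most $p^{-m/(2d)}$. So \eqref{bias} is at most $R^{-B/(2d)}\le q^{-2^{d+1}}$, which proves \eqref{weyl}.
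\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{bilinear}}
We use the classical evaluation of Kloosterman sums to prime power moduli; see \cite[Lemmas 12.2 and 12.3]{IK}, and \cite[\S3.1]{MQW} for powers of $2$. Together with twisted multiplicativity it gives the following. If $q_0^8\mid q$, then
\begin{equation}\label{salie}
\Kl(n;q)=\sum_{w\in\Z_q^\times,\ w^2=n}\vartheta(w)e_q(2w),
\end{equation}
where $|\vartheta(w)|\le\sqrt2$ and $\vartheta(w)$ depends only on $q$ and on $w$ modulo $8q_0$.

Take $k_1$ from Proposition \ref{fup} with $\eta/2$ in place of $\eta$. Write $q=q_1q_2$, where $q_1$ is the product of the prime powers $p^k\parallel q$ with $k\le k_1+8$. Then $q_1\le q_0^{O(1)}$. We may assume that $q$ is large and that $q_1\le q^{\eta/4}$, since otherwise the claim is trivial for large $A(\eta)$. At a cost of $q_0^{O(1)}$, fix $m\equiv m_0$ and $n\equiv n_0$ modulo $16q_0q_1$. The kernel is then a constant, of size at most $q_1$, times a kernel of the same type modulo $q_2$. We may assume $(m_0n_0,q_2)=1$, as the latter kernel otherwise vanishes.

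For the first two kernels, write $m=m_0y^2$ and $n^{\pm1}=n_0^{\pm1}v^2$ with $y,v\in1+8q_0\Z_{q_2}$. By \eqref{salie}, the kernel modulo $q_2$ is a combination, with bounded coefficients, of at most $q_0$ functions $e_{q_2}(2w_0yv)$ with $w_0$ a unit. Put $q_3=q_2/(2,q_2)$. After multiplying $v$ by a unit, each of these functions is $e_{q_3}(yv)$, and $m=c_1y^2$, $n=c_2v^{\pm2}$. For the third kernel, put $q_3=q_2$. It too has the form $e_{q_3}(yv)$, with $m=y^{-1}$ and $n=c_2v^{-1}$.

In all cases $|m|,|n|\le q_3^{1-\eta/2}$, so the maps $m\mapsto y$ and $n\mapsto v$ are injective modulo $q_3$. The bilinear form is thus $q_3^{1/2}$ times an inner product of the kind bounded in Proposition \ref{fup}. \qed

\medskip

We return to our sequence of moduli and record a consequence.

\begin{lemma}\label{trilinear}
For $0<\eta<1$ there is $\delta>0$ such that the following holds. Let $(c,q)=1$, $HM\le q^{1-\eta}$, $1\le H\le Mq^{-\eta}$ and $|b_{h,m}|\le1$. Then
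\[
\sum_{1\le x\le q^{1-\eta}}\ \sum_{\substack{H\le h<2H,\ M\le m<2M\\(hm,q)=1}}a_xb_{h,m}e_q(cxh\bar m)\ll q^{\frac12-\delta}\|a\|_2(HM)^{\frac12}.
\]
\end{lemma}

\begin{proof}
Let $w(x)=\exp(-(x/q^{1-\eta})^2)$. Apply the Cauchy--Schwarz inequality in $x$, insert the weight $w$ and open the square. By Poisson summation, $\sum_{x\in\Z}w(x)e_q(xy)\ge0$ for every $y$. We may therefore replace $b_{h,m}$ by a majorant $W(m/M)$, with $W\ge0$ smooth and supported in $[\frac12,3]$. It remains to prove that
\[
\sum_{|x|\le q^{1-\eta+\epsilon}}|\Phi(x)|^2\ll q^{1-2\delta}HM,\qquad\Phi(x)=\sum_{\substack{H\le h<2H,\ m\ge1\\(hm,q)=1}}W\Big(\frac mM\Big)e_q(cxh\bar m).
\]
Fix $g=(x,q)$, for which there are $O(q^\epsilon)$ choices, and write $x=gx'$, $q=gq'$. If $g>q^{\eta/2}$, extend the sum to all $x'$ modulo $q'$. By orthogonality and the divisor bound, it is
\[
\ll q'\,\#\{hm'\equiv h'm\ (\mathrm{mod}\ q')\}\ll q^\epsilon HM(q'+HM)\ll q^{1-\eta/2+\epsilon}HM .
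\]

Now let $g\le q^{\eta/2}$. By M\"obius inversion, remove the coprimality of $m$ to the primes which divide $q$ but not $q'$. This replaces $M$ by $M/e$ and $c$ by $c\bar e$, with $e\mid q_0$, and costs $q^{o(1)}$. Apply Poisson summation in $m$ modulo $q'$, with dual variable $n$. The term $n=0$ vanishes because $q'$ is not squarefree. Put $y=hn$. Up to a negligible error, $\Phi(gx')$ is then a sum of $q^{o(1)}$ expressions
\[
\frac M{\sqrt{q'}}\sum_{0<|y|\le q^\epsilon Hq'/M}\gamma_y\Kl(c'x'y;q'),\qquad\gamma_y\ll q^\epsilon,\quad(c',q')=1,
\]
with $\gamma_y$ and $c'$ independent of $x'$. Both $|x'|$ and $|y|$ are at most $q'^{\,1-\eta/2}$. By Theorem \ref{bilinear} and duality,
\[
\sum_{x'}|\Phi(gx')|^2\ll q^\epsilon\,\frac{M^2}{q'}\,q'^{\,1-2\delta(\eta/2)}\,\frac{Hq'}M\ll q^{1-2\delta(\eta/2)+\epsilon}HM. \qedhere
\]
\end{proof}

\subsection{Proof of Propositions \ref{hermitian} and \ref{cross}}

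\subsubsection*{\bf The diagonal}
In the next lemma the integrals are over $a,b,a',b'$ on the line with real part $1$, and $T=|a|+|b|+|a'|+|b'|$. Put
\begin{equation}\label{kernel}
\mathcal K=\frac{(a+b')(a'+b)}{(a+a')(b+b')}=1+\frac{(a-b)(a'-b')}{(a+a')(b+b')}.
\end{equation}

\begin{lemma}\label{diag}
Suppose that $\mathcal W_q(a,b,a',b')\ll\exp(-cT^{3/4})$ for some $c>0$, and that $\mathcal W_q\to\mathcal W$ pointwise. Let
\[
\cD(\chi)=\sum_{n,m,n',m'}\frac{\mu(m)\mu(m')\chi(nm)\bar\chi(n'm')}{\sqrt{nmn'm'}}\int\frac{\mathcal W_q}{(n^am^bn'^{a'}m'^{b'})^{1/\cL}} .
\]
Assume, for some fixed $\eta>0$, that the absolute values of the terms with $nmn'm'>q^{2-\eta}$ sum to $O(q^{-10})$. Then $\Ex\cD\to\int\mathcal{WK}$. If $\bar\chi(n'm')$ is replaced by $\chi(n'm')$, then $\Ex\cD\to\int\mathcal W$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{large} with any $\eta'\le\frac15$. For a prime $\ell$, let $x,y,x',y'$ be the values of $\ell^{-1/2-s/\cL}$ at $s=a,b,a',b'$, and expand
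\[
\frac{(1-yX)(1-y'X^{-1})}{(1-xX)(1-x'X^{-1})}=\sum_{j\in\Z}z_\ell(j)X^j\qquad(|X|=1).
\]
Then $\widehat\cD(\rho)=\int\mathcal W_q\prod_{\ell\nmid q}z_\ell(v_\ell(\rho))$. Put $\theta_\ell=\min(1,T\log\ell/\cL)$. Both $x-y$ and $x'-y'$ are $O(\theta_\ell\ell^{-1/2})$, so
\begin{equation}\label{zj}
z_\ell(j)\ll\theta_\ell\,\ell^{-9|j|/20}\quad(j\ne0),\qquad z_\ell(0)=1+\frac{(x-y)(x'-y')}{1-xx'} .
\end{equation}
We compare $z_\ell(0)$ with the Euler factor $Z_\ell$ of
\[
Z=\frac{\zeta(1+\frac{a+a'}\cL)\zeta(1+\frac{b+b'}\cL)}{\zeta(1+\frac{a+b'}\cL)\zeta(1+\frac{a'+b}\cL)} .
\]
We have $Z_\ell^{\pm1}=1+O(\theta_\ell/\ell)$ and $z_\ell(0)/Z_\ell=1+O(\theta_\ell/\ell^2)$. Moreover,
\[
\sum_{\ell\mid q}\frac{\theta_\ell}\ell\le\Big(\frac T\cL\Big)^{1/2}\sum_{\ell\mid q}\frac{\sqrt{\log\ell}}\ell=o(T^{1/2}).
\]
Each zeta value in $Z$ is $O(\cL)$, and its reciprocal is $O(T^2/\cL)$. The latter bound follows from the pole if $T/\cL$ is small, and from the trivial bound $O(\cL)$ otherwise. Hence $Z\ll T^4$, and $Z\to\mathcal K$ pointwise. It follows that $\prod_{\ell\nmid q}z_\ell(0)\to\mathcal K$ pointwise, and that for an absolute constant $C$,
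\[
\prod_{\ell\nmid q}z_\ell(v_\ell(\rho))\ll e^{O(\sqrt T)}(\Ht\rho)^{-9/20}\prod_{\ell\mid\Ht\rho}C\theta_\ell .
\]
By Lemma \ref{small}, the sum of these bounds over $\rho\in\cC$ with $1<\Ht\rho\le q^{1/5}$ is at most $\exp(O(T^{5/7}))$ and tends to $0$ pointwise. Since $\frac57<\frac34$, dominated convergence gives the first claim.

For the second claim, replace $X^{-1}$ by $X$ in the definition of $z_\ell$. Then $z_\ell(0)=1$, and the first bound in \eqref{zj} still holds.
\end{proof}

\subsubsection*{\bf The mean of $D_F\overline{D_G}$}
Condition \eqref{region} says that $\alpha+\beta<1$ or $\beta<\alpha$. Hence every pair $(\alpha,\beta)\in\supp^+F$, $(\alpha',\beta')\in\supp^+G$ falls under one of the three cases below, possibly after exchanging $F$ and $G$. The cases are defined by strict inequalities. By compactness and a partition of unity, we may assume that $F$ and $G$ are supported in small closed squares, and that one case holds on the whole product of these squares. Pieces supported outside $[0,\infty)^2$ contribute to neither side.

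\subsubsection*{Case $1$: $\alpha+\beta+\alpha'+\beta'<2$}
Apply Lemma \ref{diag} with $\mathcal W_q=\widetilde F(a,b)\widetilde{\bar G}(a',b')$. In the second form of \eqref{kernel}, write
\[
\frac1{(a+a')(b+b')}=\int_0^\infty\!\!\int_0^\infty e^{-(a+a')\alpha-(b+b')\beta}\,d\alpha\,d\beta .
\]
By Laplace inversion the limit is $F(0,0)\overline{G(0,0)}+\int_0^\infty\int_0^\infty\partial F\,\overline{\partial G}$. The integrand vanishes unless $\alpha<1$, so this is the value claimed.

\subsubsection*{Case $2$: $\beta+\beta'<\alpha+\alpha'$}
Apply Lemma \ref{afe} to both factors. The root numbers cancel, and the variables may be restricted to $hmh'm'\le q^{2-\eta}$ for some $\eta>0$. Lemma \ref{diag} applies with $n=h'$, $n'=h$ and
\[
\mathcal W=\widetilde F(-a',b)\widetilde{\bar G}(-a,b')e^{a+a'} .
\]
Use the first form of \eqref{kernel} and $e^{a+a'}/(a+a')=\int_{-\infty}^1e^{(a+a')\alpha}d\alpha$. The limit is
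\[
\int_0^\infty\!\!\int_{-\infty}^1\partial F\,\overline{\partial G}\,d\alpha\,d\beta .
\]
The integrand vanishes unless $\alpha>0$, and $F(0,0)G(0,0)=0$. So this is again the value claimed.

\subsubsection*{Case $3$: $\alpha+\beta<1<\alpha'+\beta'$ and $\beta'<\alpha'$}
The supports are disjoint, so we must show that the limit is $0$. For some $\eta>0$ we have $D_F=\sum_{x\le q^{1-\eta}}a_x\chi(x)$, with $\|a\|_2\ll q^\epsilon$. By Lemmas \ref{afe} and \ref{rootavg},
\[
|\Ex D_G\overline{D_F}|\le q^{-1/2}\sum_{c\in\cC}\Big|\sum_{(xhm,q)=1}\bar a_x\frac{\mu(m)G^*(h,m)}{\sqrt{hm}}e_q(cxh\bar m)\Big| .
\]
If $\eta$ is small enough, every non-negligible dyadic range $h\asymp H$, $m\asymp M$ has $HM\le q^{1-\eta}$ and $H\le Mq^{-\eta}$. Lemma \ref{trilinear} bounds the right side by $q^{-\delta+\epsilon}$. This proves Proposition \ref{hermitian}.

\subsubsection*{\bf The mean of $D_FD_G$}
If (ii) holds and (i) fails, then $\beta+\beta'<1<\alpha+\alpha'$. Localizing as before, we may assume that this condition, or (i), or (iii), holds on the whole product of the two squares. Under (i), the result is the second part of Lemma \ref{diag}. In the other two cases $F(0,0)G(0,0)=0$.

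If $\beta+\beta'<1<\alpha+\alpha'$, apply Lemma \ref{afe} to both factors, separate the variables and use Lemma \ref{rootavg}. For each $c\in\cC$ we obtain $q^{-1/2}$ times a bilinear form with kernel $\Kl(cx\bar y;q)$, where $x=hh'$ and $y=mm'$ are at most $q^{1-\eta}$. The coefficients have $\ell^2$ norms $O(q^\epsilon)$. By Theorem \ref{bilinear}, the total is $O(q^{-\delta(\eta)+\epsilon})$.

Under (iii), apply Lemma \ref{afe} to $D_G$ only, so that $h\le q^{\delta_1}$. For fixed $c$ and $h$ the kernel is $e_q(ch\bar x\bar y)$, where $x=nm$ and $y=m'$ are at most $q^{2/3}$. By Theorem \ref{bilinear}, the total is
\[
\ll q^{-\delta_1+\epsilon}\sum_{h\le q^{\delta_1}}h^{-1/2}\ll q^{-\delta_1/2+\epsilon}.
\]
This proves Proposition \ref{cross}. \qed

\subsection{Proof of Proposition \ref{centre}}
We will write $D_{C_u}$ as an average of products $AB$, where $A$ and $B$ have bounded mean square. We then show that the measures $|A|^2$ and $|B|^2$ on $\cO$ become mutually singular as $u\to0$.

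\subsubsection*{\bf Factorization}
Take a test function $g$ supported in $(-\frac12,\frac12)$ with $g(0)=1$, and write $g(x)=\int_\R\check g(\sigma)e^{-i\sigma x}d\sigma$. Take a test function $\Omega_0$ supported in $(-1,1)$ and equal to $1$ on $[0,\frac12]$, and put $\Omega_\sigma(x)=\Omega_0(x)e^{-i\sigma x}$. Let $A_\sigma$ and $B_\sigma$ be the sums $D_F$ attached to
\[
V\Big(\frac{\alpha-1/2}u\Big)\Omega_\sigma\Big(\frac\beta u\Big)\qquad\text{and}\qquad\Omega_\sigma\Big(\frac\alpha u\Big)W\Big(\frac{\beta-1/2}u\Big)
\]
respectively. Each is a sum over $n$ times a sum over $m$. Regrouping the four sums gives $A_\sigma B_\sigma=D_{C_u}D_{\Omega_\sigma(\alpha/u)\Omega_\sigma(\beta/u)}$. So by \eqref{one},
\[
D_{C_u}=\int_\R\check g(\sigma)A_\sigma B_\sigma\,d\sigma .
\]
For small $u$, Case 1 above shows that the mean squares of $A_\sigma$ and $B_\sigma$ have limits which are $O(1+\sigma^2)$, uniformly in $u$. Changing $\sigma$ only translates the Laplace transforms vertically. The proof of Lemma \ref{diag} therefore also bounds these mean squares by $\exp(O_u(1+|\sigma|^{5/7}))$, uniformly in $q$. Since $\check g(\sigma)\ll\exp(-c|\sigma|^{3/4})$, Fatou's lemma and dominated convergence reduce the proposition to showing, for fixed $\sigma$, that
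\begin{equation}\label{AB}
\lim_{u\to0}\limsup\Ex|A_\sigma B_\sigma|=0 .
\end{equation}
We drop the subscript $\sigma$.

\subsubsection*{\bf Sums over primes}
Let $z=q^u$. Fix $K>1$ and bounded piecewise continuous functions $\varphi_1,\dots,\varphi_J$ on $[1,K]$. Define $S(\chi)\in\R^J$ by
\[
S_j(\chi)=\re\sum_{z<\ell\le z^K}\frac{\chi(\ell)}{\sqrt\ell}\varphi_j\Big(\frac{\log\ell}{\log z}\Big).
\]
For large $q$, none of these primes divides $q$. Define a centred Gaussian vector $\Gamma$ and, for real $\tau$, a vector $\mathbf m(\tau)$ by
\[
\E\,\Gamma_i\Gamma_j=\frac12\re\int_1^K\varphi_i\bar\varphi_j\frac{dv}v,\qquad\mathbf m_j(\tau)=\re\int_1^K\varphi_j(v)e^{i\tau v}\frac{dv}v .
\]
We claim that there are integrable functions $w_A,w_B\ge0$, independent of $K$ and the $\varphi_j$, such that for every polynomial $\Pi$,
\begin{equation}\label{tilt}
\begin{aligned}
\lim_{u\to0}\lim\Ex|A|^2\Pi(S)&=\int_\R w_A(\tau)\,\E\,\Pi(\Gamma+\mathbf m(\tau))\,d\tau,\\
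\lim_{u\to0}\lim\Ex|B|^2\Pi(S)&=\int_\R w_B(\tau)\,\E\,\Pi(\Gamma-\mathbf m(\tau))\,d\tau .
\end{aligned}
\end{equation}

For small $u$, Lemma \ref{large} applies to $\cD=|A|^2\Pi(S)$, whose length is $q^{1+O(u)}$. We take $\eta'=u$. Let $X$ be a random completely multiplicative function, with $X(p)=0$ for $p\mid q$ and the other $X(\ell)$ independent and uniform on the unit circle. Then $\widehat\cD(\rho)=\E\,\overline{X(\rho)}\cD(X)$. Neither the sum over $m$ in $A$ nor a fraction $\rho$ of height at most $z$ involves a prime greater than $z$. Apply Laplace inversion to the sums over $n$ in $A$ and $\bar A$, with exponents $s,s'$ of positive real part. By independence, the only effect of $\Pi(S)$ on the integral for $\widehat\cD(\rho)$ in the proof of Lemma \ref{diag} is to multiply the integrand by
\[
\Psi(s,s')=\frac{\E\,\Pi(S(X))\Theta}{\E\,\Theta},\qquad\Theta=\prod_{z<\ell\le z^K}\Big(1-\frac{X(\ell)}{\ell^{1/2+s}}\Big)^{-1}\Big(1-\frac{\overline{X(\ell)}}{\ell^{1/2+s'}}\Big)^{-1}.
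\]
Let $S^{(\ell)}$ be the contribution of $\ell$ to $S(X)$. For $\mathbf t$ in a bounded subset of $\mathbb C^J$, the quotient $\E\,e^{\mathbf t\cdot S}\Theta/\E\,\Theta$ is the product over $z<\ell\le z^K$ of
\[
1+\frac12\E(\mathbf t\cdot S^{(\ell)})^2+\frac1{2\ell}\sum_jt_j\big(\bar\varphi_j\ell^{-s}+\varphi_j\ell^{-s'}\big)+O(\ell^{-3/2}),
\]
where $\varphi_j$ is evaluated at $\log\ell/\log z$. Apply Mertens' theorem, and then Cauchy's formula in $\mathbf t$. We find that $\Psi$ is uniformly bounded, and that for $s=a/\log z$, $s'=a'/\log z$ it tends to
\[
\Psi_\infty(a,a')=\E\,\Pi\Big(\Gamma+\frac12\int_1^K\big(\bar\varphi(v)e^{-av}+\varphi(v)e^{-a'v}\big)\frac{dv}v\Big).
\]
This function is entire and bounded in vertical strips. Rescaling the four variables by $u$, we obtain
\[
\lim\Ex|A|^2\Pi(S)=\int\widetilde V(a)\widetilde{\bar V}(a')\widetilde\Omega(b)\widetilde{\bar\Omega}(b')\,e^{(a+a')/2u}\,\mathcal K\,\Psi_\infty(a,a'),
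\]
where all four lines may be moved back to real part $1$. Now move $a'$ to real part $-2$. The new integral is $O(e^{-1/2u})$. In the residue at $a'=-a$, move $a$ to the imaginary axis, $a=i\tau$, and evaluate the integrals over $b,b'$ as in Case 1. This gives the first line of \eqref{tilt}, with
\[
w_A(\tau)=\frac1{2\pi}|\widetilde V(i\tau)|^2\int_0^\infty|i\tau\Omega(y)+\Omega'(y)|^2\,dy .
\]
For $B$ the roles of $n$ and $m$ are exchanged. This leaves $\mathcal K$ unchanged and replaces $\Theta$ by $\Theta^{-1}$, which changes the sign of the shift. The second line follows, with $W$ in place of $V$.

The two mixtures of Gaussians in \eqref{tilt} are determined by their moments, because $\mathbf m(\tau)$ is bounded. Apply the method of moments along any sequence $u\to0$, with $q$ growing sufficiently fast. For every closed set $\mathcal F\subseteq\R^J$, it gives
\begin{equation}\label{closed}
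\limsup_{u\to0}\limsup\Ex|A|^21_{S\in\mathcal F}\le\int_\R w_A(\tau)\,\mathbb P(\Gamma+\mathbf m(\tau)\in\mathcal F)\,d\tau,
\end{equation}
and likewise for $B$, with $w_B$ and $-\mathbf m(\tau)$.

\subsubsection*{\bf The barrier}
Fix $\Delta\ge1$ and $\epsilon>0$. Let $n_1$ be large, and put $n_{i+1}=n_i^2$ for $1\le i<I$, where $(19/20)^I<\epsilon$. Take $K=e^{n_I}$. As the functions $\varphi_j$, take
\[
\varphi_{n,t}(v)=e^{-itv}1_{e^{\sqrt n}<v\le e^n},\qquad n\in\{n_1,\dots,n_I\},\quad t\in e^{-n}\Z\cap[-\Delta,\Delta].
\]
Then $\Gamma_{n,t}$ has variance $\frac12(n-\sqrt n)$, and the families belonging to different $n$ are independent. Also
\[
\mathbf m_{n,t}(\tau)=\int_{e^{\sqrt n}}^{e^n}\cos((\tau-t)v)\frac{dv}v .
\]
This is always at least $-C$, for an absolute constant $C$. It is at least $n-\sqrt n-1$ if $|\tau-t|\le e^{-n}$. Let $\mathcal E$ be the open set of vectors $(x_{n,t})$ such that $x_{n,t}>n$ for some $(n,t)$.

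Let $|\tau|\le\Delta$, and for each $n$ choose $t$ within $e^{-n}$ of $\tau$. As $n\to\infty$, the probability that $\Gamma_{n,t}>\sqrt n+1$ tends to the probability that a standard normal variable exceeds $\sqrt2$, which is greater than $\frac1{20}$. By independence,
\[
\mathbb P(\Gamma+\mathbf m(\tau)\notin\mathcal E)\le(19/20)^I<\epsilon .
\]
On the other hand, for every $\tau$ the union bound gives
\[
\mathbb P(\Gamma-\mathbf m(\tau)\in\overline{\mathcal E})\ll\Delta\sum_{i\le I}e^{n_i}\exp\Big(-\frac{(n_i-C)^2}{n_i-\sqrt{n_i}}\Big)\ll\Delta\sum_{i\le I}e^{-\sqrt{n_i}},
\]
so this probability is less than $\epsilon$ if $n_1$ is large.

By the Cauchy--Schwarz inequality,
\[
\Ex|AB|\le\big(\Ex|A|^21_{S\notin\mathcal E}\big)^{1/2}\big(\Ex|B|^2\big)^{1/2}+\big(\Ex|A|^2\big)^{1/2}\big(\Ex|B|^21_{S\in\overline{\mathcal E}}\big)^{1/2}.
\]
Hence \eqref{closed} gives
\[
\limsup_{u\to0}\limsup\Ex|AB|\ll\Big(\epsilon+\int_{|\tau|>\Delta}w_A(\tau)\,d\tau\Big)^{1/2},
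\]
with an implied constant independent of $\epsilon$ and $\Delta$. Letting $\epsilon\to0$ and $\Delta\to\infty$ proves \eqref{AB}. This completes the proof of Proposition \ref{centre}, and with it the proof of Theorem \ref{cosetthm}. \qed

\subsection{The case of full and thin Galois orbits}\label{thin}
Let $\chi$ be primitive modulo $q$, and put $t=q_0\phi(q_0)$. Every prime factor of $\phi(q)$ divides $t$, so $(a,\phi(q))=1$ implies $(a+t,\phi(q))=1$. The Galois orbit of $\chi$ is therefore a union of cosets of the group generated by $\chi^t$. If $p^k\parallel q$, then the order of $\chi$ is divisible by $p^{k-1}$ for odd $p$, and by $2^{k-2}$ for $p=2$. This order is thus at least $q/(2q_0)$, and the group generated by $\chi^t$ has index at most $2q_0t\le q_0^4$. So Theorem \ref{cosetthm} with constant $\delta$ implies Theorem \ref{mainthm} with constant $\delta/4$. \qed

\medskip

Finally, let $q=p^k$ with $p$ odd, and let $0\le\kappa\le k-1$. The thin orbit of $\chi$ considered in \cite{KMN} is
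\[
\cO_\kappa=\{\chi^a:(a,\phi(q))=1,\ a\equiv1\bmod p^{k-1-\kappa}(p-1)\}.
\]
It is a union of cosets of the group of characters of order dividing $p^{\min(\kappa,k-2)}$, which has index at most $p^{k-\kappa+1}$. With $\delta$ as in Theorem \ref{cosetthm}, we conclude that \eqref{main} holds for $\cO_\kappa$ whenever $k\ge2/\delta$ and $\kappa\ge(1-\delta/2)k$.

\end{document}
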